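\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\ass}[2]{\vskip0.3cm\noindent{\bf {#1}}. {\sl {#2}}\vskip0.3cm\noindent}
\newcommand{\A}{{\mathbb A}}
\newcommand{\N}{{\rm N}}
\newcommand{\hgt}{{\rm ht}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}

\begin{document}

\title{Non-vanishing of central $L$-values for ring class characters of a quadratic extension of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Introduction}

\bigskip

Let $F$ be a number field, $\A$ its ring of adeles and $E$ a quadratic extension of $F$. Let $\pi$ be a unitary cuspidal automorphic representation of $GL_2(\A)$, with central character $\omega$ and base change $\pi_E$. Fix a unitary character $\chi$ of $E^\times\backslash\A_E^\times$ whose restriction to $\A^\times$ is $\omega^{-1}$. A {\it ring class character} is a character $\nu$ of {\it finite order} of $E^\times\A^\times\backslash\A_E^\times$. The functions $L(s,\pi_E\otimes\chi\nu)$ are self-dual. One expects that, when their sign is $+1$, many of them are non-zero at $s=1/2$.

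When $E/F$ is a CM extension, such statements have been proved by Cornut and Vatsal [CV] and by Michel and Venkatesh [MV1], using equidistribution of CM points. Otherwise, the group of units of relative norm $1$ is infinite, its rank being the number of archimedean places of $F$ that split in $E$. Equidistribution then produces a character with non-zero central value, but does not control its archimedean components, so that it need not have finite order. For real quadratic fields the difficulty was raised by Michel; see [CN], question 1.1 and section 2. Constantinescu and Nordentoft [CN] answer his question on average over the field. The characters of finite order are those needed in arithmetic applications, such as that of Darmon and Rotger [DR]. Rohrlich's theorem [R] gives non-vanishing twists of finite order over any number field, but not by ring class characters. The quadratic ring class characters coming from $F$ lead to products of two quadratic twists, a problem studied over ${\mathbb Q}$ (see [Li]). The preprint [VO] considers averages over ring class characters for totally real $F$, by means of shifted convolution sums; we make no use of it.

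We treat here a fixed extension $E/F$, with $F$ arbitrary and units of arbitrary rank, under the following hypothesis. Let $\psi$ be a non-trivial character of $F\backslash\A$.

\medskip

(H) For every place $v$ of $F$, one has $\epsilon(1/2,\pi_{E,v}\otimes\chi_v,\psi_v\circ{\rm tr})=\omega_v(-1)$.

\medskip

\noindent This equality is automatic if $v$ splits in $E$ or if $\pi_v$ is not square integrable. The following statement is proved in section 5.

\ass{Theorem}{Assume (H). Let $S$ be a finite set of places of $F$, let $m\geq1$ and $\varepsilon>0$. There are infinitely many squarefree ideals $\fc$ of $F$, prime to $S$, for which one has
$$L(1/2,\pi_E\otimes\chi\nu)\neq0$$
for at least $\N\fc^{1/2-\varepsilon}$ ring class characters $\nu$ of conductor dividing $\fc$, of order $>m$, and trivial on $E_v^\times$ for all $v\in S$.}

If one does not prescribe the ramification, only the real places impose a condition.

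\ass{Corollary}{Suppose that $\omega=1$ and that $\pi_v$ is not square integrable at any real place $v$ which becomes complex in $E$. Then $L(1/2,\pi_E\otimes\nu)\neq0$ for ring class characters $\nu$ of arbitrarily large order.}

The condition on the real places is empty if $F$ is totally imaginary, or if $E$ is totally real. In these two cases the corollary applies to every cuspidal representation of $PGL_2(\A)$, for example to those attached to modular elliptic curves.

{\bf Remark.} We prove nothing about families in which some of the local signs are opposite to those of (H), even if their product is $+1$. In particular the corollary does not cover a holomorphic Hilbert modular form when $E$ has a complex place. Our conductors are very special, and Michel's question itself, which concerns maximal orders of varying fields, is not answered.

\medskip

Let us describe the method. Put $T=E^\times/F^\times$, viewed as a torus over $F$. By the theorem of Tunnell and Saito, (H) says that the toric periods which detect our $L$-values live on $GL_2$ itself, where Whittaker expansions are available. Summing the periods over $\nu$ gives an integral over a single compact orbit of $T(F_S)$. We arrange two things. First, the orbit has volume $\N\fc^{o(1)}$, because the units have a very small image modulo $\fc$. Moduli of this kind were used by Rohrlich [R]; we construct ours by Prachar's argument ([P], [APR]). Second, the form that we integrate is smaller than a negative power of $\N\fc$, except in an explicit region high in a cusp, where it reduces to one Whittaker term. The orbit passes through that region, and that passage gives the main term. The orbit may also return to the region at other rational points of $T$. We show that the returns which matter span a group of small rank, and remove them by a convolution at a few primes. That large values of cusp forms come from Whittaker functions is an idea found in [Te]. Excursions into the cusp are used to study geodesic periods over ${\mathbb Q}$ in [N] and [CN].

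Section 1 fixes the notation and recalls the known results that we need. Section 2 bounds the form, without reference to the torus. The conductor is chosen in section 3 and the integral is computed in section 4. Section 5 concludes.

\section{Notation, periods}

\subsection{General notation}

We identify finite places of $F$ with prime ideals $\fp$. We write $\fo_\fp$ for the ring of integers of $F_\fp$, with its measure of mass $1$, and $q=\N\fp$. Absolute values are the normalized ones. The number of prime factors of a squarefree ideal $\fc$ is denoted by $\sharp\fc$. Put $G=GL_2$,
$$n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix}.$$
Let $K_v$ be the usual maximal compact subgroup of $G(F_v)$, and $K_\fp(1)\subset K_\fp$ the kernel of reduction modulo $\fp$. For $g=zn(b)a(y)k\in G(F_v)$, with $z$ central and $k\in K_v$, put $h_v(g)=|y|_v$. For $g\in G(\A)$, put
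$$h(g)=\prod_vh_v(g_v),\qquad \hgt(g)=\max_{\gamma\in G(F)}h(\gamma g).$$
We use two standard facts, from reduction theory and from [La], chapter V:

(1) for a fixed compact subset $C$ of $PGL_2(\A)$, the number of $\gamma\in PGL_2(F)$ with $g^{-1}\gamma g\in C$ is $\ll\hgt(g)$;

(2) for $y\in\A^\times$, the number of $\xi\in F$ with $|\xi|_v\leq|y|_v$ for all $v$ is $\ll1+|y|$.

\subsection{The torus and the set $S$}

Let $\eta$ be the quadratic character attached to $E/F$. Fix an embedding $E\subset M_2(F)$. Let $T$ be the torus with $T(F)=E^\times/F^\times$. The quotient $T(F)\backslash T(\A)$ is compact. If $v$ splits and $t=(t_1,t_2)\in E_v^\times$, put $H_v(t)=\max(|t_1/t_2|_v,|t_2/t_1|_v)$. Otherwise put $H_v=1$. Every negative power of $H_v$ is integrable on $T(F_v)$. We put $H=\prod_vH_v$ on $T(\A)$.

The map $t\mapsto(0,1)t$ is an isomorphism from $E$ onto $F^2$. It follows that:

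(1) $h_v(t)\asymp H_v(t)^{-1}$ on $E_v^\times$, with equality for almost all $v$;

(2) $\hgt(g)=\max_{\gamma\in E^\times}h(\gamma g)$.

The theorem becomes stronger when $S$ grows. We therefore assume that $S$ contains the archimedean and the dyadic places and that, for $\fp\notin S$:

- $E$, $\pi$, $\chi$ and $\psi$ are unramified at $\fp$;

- the ring of integers $\fo_{E,\fp}$ of $E_\fp$ is $E_\fp\cap M_2(\fo_\fp)$, and equality holds in (1);

- $q$ exceeds a large absolute constant.

\noindent The last condition justifies the numerical inequalities in $q$ used below.

For $\fp\notin S$, let $T(\fo_\fp)$ be the image of $\fo_{E,\fp}^\times$. If $\fp$ splits, $T(F_\fp)/T(\fo_\fp)\simeq{\mathbb Z}$ and $H_\fp(j)=q^{|j|}$. If $\fp$ is inert, $T(F_\fp)=T(\fo_\fp)$. In that case let $U_\fp$ be the image of $1+\fp\fo_{E,\fp}$. The group $T(F_\fp)/U_\fp$ is cyclic of order $q+1$ and acts simply transitively on the projective line over $\fo_\fp/\fp$. In particular:

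(3) an element of $\fo_{E,\fp}^\times$ maps into $U_\fp$ if and only if its lower left entry lies in $\fp$.

Put $\Lambda=T(F)\cap\prod_{\fp\notin S}T(\fo_\fp)$. This is a cocompact lattice in $T(F_S)$, generated by a finite number $r$ of elements. We fix Haar measures on the groups $T(F_v)$, $v\in S$.

\subsection{Whittaker functions}

We realize the smooth vectors of $\pi_v$ in the $\psi_v$-Whittaker model. An invariant scalar product is
$$(W,W')=\int_{F_v^\times}W(a(y))\overline{W'(a(y))}\,d^\times y,$$
and every function in $C_c^\infty(F_v^\times)$ has the form $y\mapsto W(a(y))$. By [BB], the local exponents of unitary cuspidal representations of $G(\A)$ have real part at most $7/64$ in absolute value. Since $1/2-7/64>1/3$, we have the following bounds (for the first, see [MV2], 3.2.3).

(1) For $W\in\pi_v$ and $A>0$, $W(g)\ll h_v(g)^{1/3}(1+h_v(g))^{-A}$. If $v$ is finite, $W(g)=0$ for $h_v(g)$ large.

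(2) For $\fp\notin S$, let $W^0_\fp$ be the $K_\fp$-invariant function with $W^0_\fp(1)=1$. Then $W_\fp^0(g)=0$ if $h_\fp(g)>1$, $|W^0_\fp(g)|=1$ if $h_\fp(g)=1$, and always $|W^0_\fp(g)|\leq h_\fp(g)^{1/3}$.

(3) For $\fp\notin S$, let ${\cal T}_\fp$ be the Hecke operator, normalized as an average over $q+1$ cosets. It has norm $\leq q^{-1/3}$ on the space of $K_\fp$-invariant elements of $L^2(PGL_2(F)\backslash PGL_2(\A))$ orthogonal to the characters.

\subsection{Periods and $\epsilon$-factors}

For $\varphi\in\pi$ and a ring class character $\nu$, put
$$P(\varphi,\nu)=\int_{T(F)\backslash T(\A)}\varphi(t)\chi(t)\nu(t)\,dt,$$
the measure having mass $1$. We use the following two theorems; see also [YZZ], theorems 1.3 and 1.4.

(1) (Waldspurger [W].) If $P(\varphi,\nu)\neq0$ for some $\varphi$, then $L(1/2,\pi_E\otimes\chi\nu)\neq0$.

(2) (Tunnell [Tu], Saito [Sa].) The equality of (H) holds at $v$ if and only if ${\rm Hom}_{E_v^\times}(\pi_v\otimes\chi_v,{\mathbb C})\neq0$. This is the case if $v$ splits or if $\pi_v$ is not square integrable.

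We assume (H) until 5.3. It is used only in the next lemma.

\ass{Lemma}{Let $v\in S$. For $W\in\pi_v$, the integral
$$J_v(y)=\int_{T(F_v)}W(a(y)t)\chi_v(t)\,dt$$
converges absolutely and is continuous in $y\in F_v^\times$. For some $W$ it is not identically zero.}

Proof. By 1.2(1) and 1.3(1), the integrand is $\ll|y|_v^{1/3}H_v(t)^{-1/3}$. This gives the first assertion, and justifies the interchange of integrals in
$$\int_{F_v^\times}J_v(y)\overline{W(a(y))}\,d^\times y=\int_{T(F_v)}(\pi_v(t)W,W)\chi_v(t)\,dt.$$
We make the right side non-zero. If $T(F_v)$ is compact, (2) provides an eigenvector with character $\chi_v^{-1}$, which will do. If $v$ splits, we may compute the right side after conjugating $E_v^\times$ to the diagonal torus. For a vector whose restriction to $a(F_v^\times)$ is $\phi\in C_c^\infty(F_v^\times)$, it equals $|\int\phi(y)\chi_v(a(y))d^\times y|^2$ up to a positive constant. This is non-zero for a suitable $\phi$. $\square$

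For $v\in S$, we fix such a function $W^0_v$. We put $W^0=\prod_vW^0_v$ and
$$\varphi^0(g)=\sum_{\xi\in F^\times}W^0(a(\xi)g).$$
This is a cusp form, so it is bounded, as is each of its derivatives. By Parseval's formula on $F\backslash\A$,
$$(3)\qquad\sum_{\xi\in F^\times}|W^0(a(\xi)g)|^2\ll1\quad\text{for all }g\in G(\A).$$
Put $J=\prod_{v\in S}J_v$. We fix a compact set $\Omega\subset F_S^\times$, with non-empty interior, on which $J$ does not vanish and $\eta$ takes a constant value $\eta(\Omega)$.

From now on, implicit constants may depend on all the objects fixed in this section.

\section{Bounds}

\subsection{Statement}

Let $x$ be a large real number. Let $\fq$ be a squarefree ideal with $\sharp\fq\geq\log x$, all of whose prime factors have norm in $(x,2x]$. Put $Q=\N\fq$. The symbol $o(1)$ refers to $x\to\infty$. Thus $x=Q^{o(1)}$, and $C^{\sharp\fq}=Q^{o(1)}$ for any constant $C$.

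Let $\beta\in F^\times$ have valuation $-1$ at each $\fp\mid\fq$. For such a $\fp$, define an operator on $\pi_\fp$ by
$$D_\fp=\int_{\fo_\fp}\psi_\fp(-\beta b)\,\pi_\fp(n(b)a(\beta^{-1}))\,db.$$
Put $\Phi=(\prod_{\fp\mid\fq}D_\fp)\varphi^0$ and let $W=\prod_vW_v$ be its Whittaker function. Since $\Phi$ is an average of translates of $\varphi^0$, with coefficients of modulus $1$, we have $\Phi\ll1$.

For $g\in G(\A)$, write $g=zn(b)a(y)k$. Let $\fq(g)$ be the product of those $\fp\mid\fq$ for which the lower left entry of $k_\fp$ is a unit. It does not depend on the decomposition.

\ass{Proposition}{For $x$ large enough, independently of $\fq$ and $\beta$, the following holds. If $h(g)=\hgt(g)$ and $|\Phi(g)|\geq Q^{-1/100}$, then
$$h(g)\geq Q^{96/100}\quad\text{and}\quad\N\fq(g)\leq Q^{3/100}.$$}

\subsection{A local computation}

\ass{Lemma}{Let $\fp\mid\fq$. The function $W_\fp=D_\fp W^0_\fp$ is invariant under $K_\fp(1)$, and $y\mapsto W_\fp(a(y))$ is the characteristic function of $\beta+\fo_\fp$. Let $k\in K_\fp$, and let $\mu_j$ be the maximum of $|W_\fp(a(y)k)|$ over the $y$ of valuation $j$.

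(i) One has $\mu_j=0$ for $j<-1$, and $\mu_j\leq q^{-(j+1)/3}$ for $j\geq-1$.

(ii) If the lower left entry of $k$ lies in $\fp$, the function $y\mapsto W_\fp(a(y)k)$ is supported on a single class modulo $\fo_\fp$, of valuation $-1$.

(iii) Otherwise, $\mu_{-1}\leq2q^{-1/2}$ and $\sum_j\mu_j^2\leq5/q$.}

Proof. Put $\varpi=\beta^{-1}$, a uniformizer. The translate of $W^0_\fp$ by $a(\varpi)$ is invariant under $K_\fp(1)$, which is normal in $K_\fp$. Hence so is $W_\fp$. We have
$$W_\fp(a(y))=W_\fp^0(a(y\varpi))\int_{\fo_\fp}\psi_\fp((y-\beta)b)\,db,$$
which is the announced characteristic function. In case (ii), $k$ is upper triangular modulo $K_\fp(1)$, and (i) and (ii) follow.

In case (iii), the Bruhat decomposition modulo $\fp$ reduces us to $k=w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, because $W_\fp$ is an eigenvector for $n(\fo_\fp)$. For a unit $b$,
$$wn(b)a(\varpi)=n(-b^{-1})a(\varpi)\begin{pmatrix}b^{-1}&0\\\varpi&b\end{pmatrix}.$$
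Separating the class $b\in\fp$ from the others, we find
$$W_\fp(a(y)w)=q^{-1}W^0_\fp(a(y\varpi))\sum_{b\in(\fo_\fp/\fp)^\times}\psi_\fp(-\beta b-yb^{-1})+q^{-1}\omega_\fp(\varpi)W_\fp^0(a(y\varpi^{-1})).$$
This is zero for $j<-1$. For $j=-1$, the second term vanishes and the sum is a Kloosterman sum, bounded by $2q^{1/2}$ ([We]). For $j\geq0$, the sum is $-1$. By 1.3(2), we get $\mu_0\leq q^{-4/3}$ and $\mu_j\leq2q^{-1-(j-1)/3}$ for $j\geq1$. This gives (i) and (iii). $\square$

Together with 1.3(1) and (2), assertion (i) shows that
$$(1)\qquad W(g)\ll(h(g)/Q)^{1/3}\quad\text{for all }g\in G(\A).$$

\subsection{Points of small height}

\ass{Lemma}{If $\hgt(g)\leq Q^{1/3}$, then $|\Phi(g)|\leq Q^{-1/40+o(1)}$.}

Proof. We use Venkatesh's way of treating twisted horocycle averages [V], followed by the equidistribution of Hecke points as in [COU]. Write $\fq=\fq_1\fq_2$ with $\N\fq_1=Q^{1/20+o(1)}$. Put $\Psi=|(\prod_{\fp\mid\fq_1}D_\fp)\varphi^0|^2$. This is a non-negative function on $PGL_2(F)\backslash PGL_2(\A)$, a space to which we give mass $1$. Each of its derivatives is bounded independently of $\fq_1$ and $\beta$. By lemma 2.2, $(W_\fp,W_\fp)\leq(q-1)^{-1}(W^0_\fp,W^0_\fp)$ for $\fp\mid\fq_1$. Hence $\int\Psi\leq Q^{-1/20+o(1)}$.

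The cosets $n(b)a(\beta^{-1})K_\fp$ are $q$ of the $q+1$ cosets defining ${\cal T}_\fp$. Put ${\cal T}=\prod_{\fp\mid\fq_2}{\cal T}_\fp$. By the Cauchy--Schwarz inequality and positivity,
$$|\Phi(g)|^2\leq2^{\sharp\fq}({\cal T}\Psi)(g).$$

Write $\Psi=\Psi'+\Psi''$, where $\Psi'$ is the projection on the span of the characters. The characters that occur are quadratic and unramified outside $S$ and $\fq_1$, so there are $\ll2^{\sharp\fq}$ of them. Each coefficient is at most $\int\Psi$ in modulus. Thus $|{\cal T}\Psi'|\leq Q^{-1/20+o(1)}$.

By 1.3(3), ${\cal T}\Psi''$ and each of its derivatives have $L^2$ norm $\ll\N\fq_2^{-1/3}$. This function is invariant under a subgroup of index $\ll\N\fq_1^3$ in $\prod_\fp PGL_2(\fo_\fp)$. Sobolev's inequality on a neighbourhood of $g$, with 1.1(1), gives
$$({\cal T}\Psi'')(g)\ll\hgt(g)^{1/2}\,\N\fq_1^{3/2}\,\N\fq_2^{-1/3}\leq Q^{-3/40+o(1)}.$$
The lemma follows. $\square$

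\subsection{Points of large height}

Put $\delta=1/1000$ and let $d$ be the number of archimedean places. Let $\Xi(g)$ be the set of $\xi\in F^\times$ such that $W(a(\xi)g)\neq0$ and $h_v(a(\xi)g)\leq Q^{\delta/d}$ at every archimedean place $v$.

\ass{Lemma}{Suppose that $h(g)\geq1$. Then:

(i) $\Phi(g)=\sum_{\xi\in\Xi(g)}W(a(\xi)g)+O(Q^{-1})$;

(ii) $\Phi(g)\ll Q^{\delta}\big(1+\N\fq(g)/h(g)\big)(h(g)/Q)^{1/3}$;

(iii) $\Phi(g)\ll Q^{\delta}\big(\N\fq(g)^{-1/2}+h(g)^{-1/2}\big)$.}

Proof. Write $g=zn(b)a(y)k$, so that $|W(a(\xi)g)|=|W(a(\xi y)k)|$. If this is non-zero, then $|\xi y|_\fp$ is at most $1$ for $\fp\notin S$ prime to $\fq$, is bounded for $\fp\in S$, and is at most $q$ for $\fp\mid\fq(g)$. At the other primes dividing $\fq$, $\xi y$ lies in a fixed class modulo $\fo_\fp$. Let $R\geq1$. Applying 1.1(2) to differences, we see that the number of such $\xi$ with $|\xi y|_v\leq R$ at all archimedean places is
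$$(1)\qquad\ll R^d\big(1+\N\fq(g)/h(g)\big)\ll R^dQ.$$
The local factors of $W$ outside $S$ are bounded by $1$. By 1.3(1), a term with $|\xi y|_v>R$ at some archimedean place is therefore $\ll R^{-A}$, for any $A$. A dyadic decomposition gives (i). Assertion (ii) follows from (1) and 2.2(1), since $h(a(\xi)g)=h(g)$.

For (iii), fix the valuations $j_\fp$ of $\xi y$ at the primes $\fp\mid\fq$. Let $g'$ agree with $g$ outside $\fq$ and equal $a(y_\fp\beta^{j_\fp})$ at $\fp\mid\fq$. For the $\xi$ considered, $W^0_\fp(a(\xi)g'_\fp)=1$ at these primes, so
$$|W(a(\xi)g)|\leq|W^0(a(\xi)g')|\prod_{\fp\mid\fq}\mu_{j_\fp},$$
the numbers $\mu_{j_\fp}$ being those attached to $k_\fp$. Apply 1.4(3), then sum over the $j_\fp$ with the help of lemma 2.2. We obtain
$$\sum_{\xi\in F^\times}|W(a(\xi)g)|^2\ll5^{\sharp\fq}\,\N\fq(g)^{-1}.$$
Now (iii) follows from (i), (1) and the Cauchy--Schwarz inequality. $\square$

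\subsection{Proof of proposition 2.1}

By lemma 2.3, $h(g)>Q^{1/3}$. Lemma 2.4(iii) then gives $\N\fq(g)\ll Q^{2/100+2\delta}$. In particular $\N\fq(g)\leq h(g)$, and lemma 2.4(ii) gives $h(g)\gg Q^{1-3/100-3\delta}$. For large $x$, these imply the stated inequalities. $\square$

\section{Choice of the conductor}

\subsection{Inert primes}

\ass{Lemma}{For $x$ large, there are a positive integer $M\leq x^3$ and at least $(\log x)^3$ primes $\fp$, inert in $E$, such that $x<\N\fp\leq2x$ and $\N\fp+1$ divides $M$.}

Proof. Let $k$ be the product of the rational primes $\leq\log x$ which are unramified in $E$. Then $k\leq4^{\log x}\leq x^{3/2}$. Let $e$ run over the divisors of $k$ with exactly five prime factors. There are $\gg(\log x/\log\log x)^5$ of them, and $e\leq(\log x)^5$.

The Galois group of $E(\mu_e)/F$ is ${\rm Gal}(E/F)\times({\mathbb Z}/e{\mathbb Z})^\times$. The Siegel--Walfisz theorem for $F$ [G] asserts that primes are equidistributed among ray classes, uniformly for moduli of norm bounded by a fixed power of $\log x$. Hence the number of inert $\fp$ with $x<\N\fp\leq2x$ and $e\mid\N\fp+1$ is $\gg x/(\phi(e)\log x)$, where $\phi$ is Euler's function.

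Consider the triples $(e,\fp,u)$, with $\fp$ such a prime, $1\leq u\leq e$ and $(u,e)=1$. There are $\gg x(\log x)^4(\log\log x)^{-5}$ of them. To each we attach the integer $j=(\N\fp+1)u/e\leq2x+1$. Some $j$ is obtained at least $(\log x)^3$ times. The corresponding primes are distinct, since $j$ and $\fp$ determine the reduced fraction $u/e$. For each of them, $\N\fp+1$ divides $je$. We take $M=jk$. $\square$

\subsection{Units}

Put $B=9r+3$. If $\fc$ is a product of distinct inert primes outside $S$, put
$$U=\prod_{\fp\mid\fc}U_\fp\prod_{\fp\notin S,\ \fp\nmid\fc}T(\fo_\fp),\qquad\Lambda_\fc=T(F)\cap U.$$

\ass{Lemma}{For $x$ large, there is such an ideal $\fc$, whose prime factors have norm in $(x,2x]$, with the following properties:

(i) $\frac12(\log x)^3\leq\sharp\fc\leq(\log x)^3$ and $(-1)^{\sharp\fc}=\eta(\Omega)$;

(ii) $[\Lambda:\Lambda_\fc]\leq x^{3r}$;

(iii) an element of $\Lambda$ which lies in $U_\fp$ for all but at most $B$ primes $\fp\mid\fc$ belongs to $\Lambda_\fc$.}

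Proof. Start with the product $\fc$ of $[(\log x)^3]$ primes given by lemma 3.1. Then $\Lambda_\fc$ contains the $M$-th powers of $\Lambda$, so (ii) holds for $\fc$ and all its divisors. Suppose that some element of $\Lambda$ not in $\Lambda_\fc$ lies outside $U_\fp$ for at most $B+1$ primes $\fp\mid\fc$. Remove these primes from $\fc$. This divides $[\Lambda:\Lambda_\fc]$ by at least $2$, so the process stops after $O(\log x)$ steps. At that point, every element of $\Lambda$ lies outside $U_\fp$ either for no $\fp\mid\fc$ or for at least $B+2$ of them. Finally remove one more prime if the parity requires it. $\square$

We fix such a $\fc$. We factor it as $\fc=\fn\fq$ in such a way that the ratio $X=\N\fn/\N\fq$ satisfies
$$x^{3r+1}\leq X\leq4x^{3r+3}.$$
This is possible because moving one prime from $\fq$ to $\fn$ multiplies the ratio by at most $4x^2$. The ideal $\fq$ satisfies the assumptions of 2.1, and $\log Q\asymp(\log x)^4$. Thus any quantity $x^{O(\log x)}$ is $Q^{o(1)}$. In particular $\N\fc=Q^{2+o(1)}$. The volume $V$ of $T(F_S)/\Lambda_\fc$ is $\ll x^{3r}$.

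\subsection{Rational points of small size}

For $t\in T(\A)$, let $\fe(t)$ be the product of the $\fp\mid\fc$ with $t_\fp\notin U_\fp$. Define the {\it size} of $t$ by
$$\|t\|=H(t)\,\N\fe(t).$$
We have $\|t^{-1}\|=\|t\|\geq1$ and $\|tt'\|\leq\|t\|\,\|t'\|$. We write $t=t_St^S$ for the decomposition according to $T(\A)=T(F_S)\times T(\A^S)$. Let us show that

(1) $\|\gamma\|\gg\N\fc$ for every $\gamma\in T(F)$, $\gamma\neq1$.

Represent $\gamma$ by an element of $E^\times$, with conjugate $\bar\gamma$. The element $\N_{E/F}(1-\gamma/\bar\gamma)$ of $F$ is non-zero. Its absolute value is $\ll H_v(\gamma)$ at archimedean places, at most $H_\fp(\gamma)$ at finite places, and at most $q^{-2}$ at the primes dividing $\fc/\fe(\gamma)$. The product formula gives $\N\fc^2\ll H(\gamma)\N\fe(\gamma)^2\leq\|\gamma\|^2$, whence (1).

The size of $\gamma^S$ depends only on $\gamma$ modulo $\Lambda_\fc$. Put
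$$\Gamma=\{\gamma\in T(F)/\Lambda_\fc\ ;\ \|\gamma^S\|\leq Q^{1/5}\}.$$

\ass{Lemma}{(i) One has $|\Gamma|\ll x^{3r}$.

(ii) There is a set ${\cal R}$ of split primes outside $S$, with $2^{|{\cal R}|}\leq|\Gamma|$, having the following properties. For each $\fp\in{\cal R}$, some element of $\Gamma$ lies outside $T(\fo_\fp)$. If $\gamma\in\Gamma$ satisfies $\|\gamma^S\|\leq x^B$ and lies in $T(\fo_\fp)$ for all $\fp\in{\cal R}$, then $\gamma=1$ in $\Gamma$.}

Proof. Choose representatives of $\Gamma$, and let $Z=\{t\in T(F_S);\ H(t)\leq2\}$. If $\gamma_SZ$ meets $\gamma'_S\lambda_S Z$, with $\lambda\in\Lambda_\fc$, then $\gamma^{-1}\gamma'\lambda$ has size at most $4Q^{2/5}$, so it is trivial by (1). The sets $\gamma_SZ$ therefore embed disjointly in $T(F_S)/\Lambda_\fc$. As $Z$ has a fixed positive volume, $|\Gamma|\ll V$. This proves (i).

Consider the images of the $\gamma\in\Gamma$ with $\|\gamma^S\|\leq x^B$ in the group
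$$T(\A^S)/\prod_{\fp\notin S}T(\fo_\fp)\simeq\bigoplus_{\fp\notin S\text{ split}}{\mathbb Z},$$
and let $L$ be the subgroup they generate. We bound its rank by counting products, a device found for instance in [BKS]. Put $\rho=[\log_2|\Gamma|]+1\ll\log x$. Suppose that $\rho$ of these $\gamma$ have independent images. Their $2^\rho$ partial products are distinct, and belong to $\Gamma$ because $x^{B\rho}\leq Q^{1/5}$. This is impossible, so $L$ has rank at most $\log_2|\Gamma|$.

Choose for ${\cal R}$ a set of coordinates, in number equal to this rank, on which $L$ projects injectively. None of them vanishes identically on $L$. If $\gamma$ is as at the end of (ii), its image in $L$ is zero, so $\gamma\in\Lambda$. Moreover $\N\fe(\gamma)\leq x^B$, so $\fe(\gamma)$ has at most $B$ prime factors. By lemma 3.2(iii), $\gamma\in\Lambda_\fc$. $\square$

\subsection{The element $\beta$}

\ass{Lemma}{For $x$ large, there are a split prime $\fl\notin S$ and an element $\beta\in F^\times$ such that:

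(i) $\N\fl\asymp X$, and every element of $\Gamma$ lies in $T(\fo_\fl)$;

(ii) $\beta_S\in\Omega$, and the divisor of $\beta$ outside $S$ is $\fn\fq^{-1}\fl^{-1}$.}

Proof. The group $\A^\times/F^\times\prod_{\fp\notin S}\fo_\fp^\times$ is the product of ${\mathbb R}$ and a compact group. An ideal $\mathfrak a$ prime to $S$ has a class $[\mathfrak a]$ in it, and the image of $\Omega$ has non-empty interior. By Hecke's equidistribution theorem ([La], chapter XV), the number of primes $\fl$ with $[\fl]\in[\fn\fq^{-1}]\Omega$ is $\gg X/\log X$. The estimate is uniform in the compact component of $[\fn\fq^{-1}]$, by a finite covering argument.

These primes have norm $\asymp X$. They split, since $\eta(\fl)=(-1)^{\sharp\fc}\eta(\Omega)=1$. The relation $[\fl]\in[\fn\fq^{-1}]\Omega$ is equivalent to the existence of $\beta$ satisfying (ii). Finally, each element of $\Gamma$ lies outside $T(\fo_\fp)$ for $\ll\log Q$ primes $\fp$. This excludes $\ll x^{3r}(\log x)^4=o(X/\log X)$ primes $\fl$. $\square$

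We fix $\fl$ and $\beta$. Note that $\fl\notin{\cal R}$.

\section{Computation of a period}

\subsection{The test form}

Define $\Phi$ and $W$ as in 2.1, with the data $\fq$ and $\beta$ just chosen. Fix $t_\fl\in E_\fl^\times$ with $H_\fl(t_\fl)=\N\fl$. Let $g_1\in G(\A)$ have component $a(\beta^{-1})$ at the primes dividing $\fn$, $t_\fl$ at $\fl$, and $1$ elsewhere. Put
$$\varphi(g)=\Phi(gg_1),\qquad f(t)=W(a(\beta)tg_1)\chi(t)=\prod_vf_v(t_v).$$
Both $\varphi\chi$ and $f$ are functions on $T(\A)$ invariant under $U$. Indeed $\varphi$ is invariant under $K_\fp(1)$ for $\fp\mid\fc$, and under $\fo_{E,\fp}^\times$ for the other $\fp\notin S$.

For $\fp\mid\fn$, we have $|\beta|_\fp=q^{-1}$, and 1.2(3) shows that

(1) $h_\fp(ta(\beta^{-1}))$ equals $q$ if $t\in U_\fp$, and $q^{-1}$ for the other $t\in T(F_\fp)$.

\noindent Using 1.2(1), 1.3 and lemma 2.2, we get the following description of the factors of $f$:

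(2) for $\fp\mid\fc$, $f_\fp=1$ on $U_\fp$, and $|f_\fp|\leq q^{-1/3}$ outside $U_\fp$;

(3) for $\fp\notin S$ prime to $\fc\fl$, $f_\fp=1$ on $T(\fo_\fp)$, and $|f_\fp|\leq H_\fp^{-1/3}$;

(4) $f_\fl$ is constant of modulus $1$ on $T(\fo_\fl)$, and $|f_\fl|\leq\N\fl^{2/3}H_\fl^{-1/3}$;

(5) $f_S\ll H^{-1/3}$ on $T(F_S)$, and $\int_{T(F_S)}f_S(t)\,dt=J(\beta)$, with $|J(\beta)|\asymp1$.

\noindent For (4), note that $h_\fl(a(\beta)t_\fl)=1$. In particular,
$$(6)\qquad|f(t)|\leq Q^{o(1)}\|t\|^{-1/3}.$$

\subsection{Restriction to the torus}

\ass{Proposition}{For every $t\in T(\A)$, one has
$$\varphi(t)\chi(t)=\sum_{\gamma\in T(F),\ \|\gamma t\|\leq Q^{1/10}}f(\gamma t)+O(Q^{-1/100}).$$}

Proof. By 3.3(1), the sum has at most one term. For $\tau\in T(\A)$, let $\fe_\fn(\tau)$ and $\fe_\fq(\tau)$ be the parts of $\fe(\tau)$ dividing $\fn$ and $\fq$. By 1.2(3), $\fq(\tau g_1)=\fe_\fq(\tau)$. By 1.2(1) and 4.1(1),
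$$(1)\qquad\N\fl^{-1}\ll h(\tau g_1)\,\N\fn^{-1}H(\tau)\,\N\fe_\fn(\tau)^2\ll\N\fl.$$

Suppose first that the sum is empty. By 1.2(2), there is $\tau\in T(F)t$ with $h(\tau g_1)=\hgt(\tau g_1)$. If we had $|\varphi(t)|\geq Q^{-1/100}$, proposition 2.1 and (1) would give
$$H(\tau)\,\N\fe_\fn(\tau)^2\leq Q^{4/100+o(1)},\qquad\N\fe_\fq(\tau)\leq Q^{3/100}.$$
Then $\|\tau\|\leq Q^{1/10}$, a contradiction. The formula therefore holds in this case.

Suppose now that $\tau\in T(F)t$ has size at most $Q^{1/10}$. By (1), $h(\tau g_1)\geq1$. In view of lemma 2.4(i), it is enough to show that $\Xi(\tau g_1)$ contains no element other than $\beta$. Indeed $\beta$ satisfies the archimedean condition in the definition of this set, so it belongs to it unless $f(\tau)=0$.

Let $\xi\in\Xi(\tau g_1)$. The support conditions of 1.3 and lemma 2.2, with 4.1(1), bound $|\xi-\beta|_v$ as follows:

- by $1$ for $\fp\mid\fq/\fe_\fq(\tau)$, and by $q$ for $\fp\mid\fe_\fq(\tau)$;

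- by $q^{-1}$ for $\fp\mid\fn/\fe_\fn(\tau)$, and by $q$ for $\fp\mid\fe_\fn(\tau)$;

- by $\N\fl\,H_\fl(\tau)$ at $\fl$, and by $H_\fp(\tau)$ at the remaining $\fp\notin S$;

- by $O(H_v(\tau))$ at the finite places of $S$, and by $O(Q^{\delta/d}H_v(\tau))$ at the archimedean places.

\noindent Hence
$$\prod_v|\xi-\beta|_v\ll Q^\delta\,\|\tau\|^2\,\N\fl/\N\fn\ll Q^{\delta-4/5}.$$
The product formula forces $\xi=\beta$. $\square$

\subsection{Integration over an orbit}

For $s\in T(\A^S)$, put
$$I(s)=\int_{T(F_S)/\Lambda_\fc}\varphi(ts)\chi(ts)\,dt.$$
Clearly $I(s)\ll V$. Write $f^S=\prod_{\fp\notin S}f_\fp$.

\ass{Lemma}{If $\|s\|\leq Q^{1/10}$, then
$$I(s)=J(\beta)\sum_{\gamma\in\Gamma}f^S(\gamma^Ss)+O(Q^{-1/100+o(1)}).$$}

Proof. We integrate proposition 4.2. The error is $O(VQ^{-1/100})$. After unfolding, the main term is
$$\sum_{\gamma\in T(F)/\Lambda_\fc}f^S(\gamma^Ss)\int_{t\in T(F_S),\ \|t\gamma^Ss\|\leq Q^{1/10}}f_S(t)\,dt.$$
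The domain of integration is empty unless $\gamma\in\Gamma$. For each $\gamma\in\Gamma$, we extend it to all of $T(F_S)$. On the added part, 4.1(6) bounds $|f(t\gamma^Ss)|$ by $Q^{-1/40+o(1)}H(t)^{-1/12}$, and $H^{-1/12}$ is integrable. Since $V$ and $|\Gamma|$ are $\ll x^{3r}$, the lemma follows. $\square$

\subsection{Isolating the main term}

\ass{Proposition}{There is $s\in T(\A^S)$ such that $|I(s)|\geq Q^{-o(1)}$.}

Proof. For $\fp\in{\cal R}$, regard $f_\fp$ as a sequence indexed by ${\mathbb Z}$. Consider the convolution algebra of sequences, with the norm $\sum_j|u(j)|q^{|j|/4}$. By 4.1(3), the distance from $f_\fp$ to the unit is at most $2\sum_{j\geq1}q^{-j/12}\leq1/2$. So $f_\fp$ has an inverse of norm at most $2$. Let $c_\fp(j)$ be the value of this inverse at $-j$. Then $\sum_jc_\fp(j)f_\fp(i+j)$ is $1$ for $i=0$, and $0$ otherwise.

Let $s$ run over $\prod_{\fp\in{\cal R}}T(F_\fp)/T(\fo_\fp)$ and put $c(s)=\prod_{\fp\in{\cal R}}c_\fp(s_\fp)$. We have
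$$(1)\qquad\sum_s|c(s)|\,\|s\|^{1/4}\leq2^{|{\cal R}|}\leq|\Gamma|=Q^{o(1)}.$$
Multiply the formula of lemma 4.3 by $c(s)$ and sum over $s$. For $\|s\|>Q^{1/10}$, where that lemma does not apply, both $I(s)$ and the main term are $\ll x^{3r}$; here we use 4.1(2)--(4) and lemma 3.4(i). By (1), these $s$ contribute $O(Q^{-1/40+o(1)})$. Therefore
$$\sum_sc(s)I(s)=J(\beta)\sum_{\gamma}f^S(\gamma^S)+o(1),$$
where $\gamma$ now runs over the elements of $\Gamma$ which lie in $T(\fo_\fp)$ for all $\fp\in{\cal R}$.

The term $\gamma=1$ has modulus $1$. For the others, lemma 3.3(ii) gives $\|\gamma^S\|>x^B$. As they lie in $T(\fo_\fl)$, 4.1(2)--(4) give $|f^S(\gamma^S)|\leq x^{-B/3}$. Their total is $\ll x^{3r-B/3}=x^{-1}$. Thus $|\sum_sc(s)I(s)|\gg1$, and we conclude by (1). $\square$

\section{Non-vanishing of $L$-values}

\subsection{A mean square}

Put ${\cal C}=T(\A)/T(F)T(F_S)U$. This group is finite. Its characters are the ring class characters of conductor dividing $\fc$ which are trivial on $E_v^\times$ for $v\in S$.

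\ass{Lemma}{One has $\sum_{\nu}|P(\varphi,\nu)|^2\leq Q^{-1+o(1)}$, where $\nu$ runs over the characters of ${\cal C}$.}

Proof. Let $\fp\mid\fq$, and let $\kappa\subset\kappa'$ be the residue fields of $F_\fp$ and $E_\fp$. Identify the column vectors $\kappa^2$ with $\kappa'$, as a $\kappa'$-module, so that the two basis vectors become $1$ and some $\vartheta\notin\kappa$. The coset $n(b)a(\beta^{-1})K_\fp$ corresponds to the sublattice of $\fo_\fp^2$ lying over the line through $b+\vartheta$. Hence it equals $t_ba(\beta^{-1})K_\fp$, where $t_b\in\fo_{E,\fp}^\times$ reduces to $(b+\vartheta)/\vartheta$. It follows that
$$P(\varphi,\nu)=P(\varphi',\nu)\prod_{\fp\mid\fq}\Big(q^{-1}\sum_{b\in\kappa}\psi_\fp(-\beta b)\,\nu_\fp(t_b)^{-1}\Big),$$
where $\varphi'$ is a right translate of $\varphi^0$ independent of $\nu$.

Up to a factor of modulus $1$, the sum over $b$ is $\sum_b\psi'(b)\nu'(b+\vartheta)$, with $\psi'$ a non-trivial character of $\kappa$ and $\nu'$ a character of $\kappa'^\times$. It is the coefficient of degree $1$ in the $L$-function of the character $g\mapsto\psi'(g_1)\nu'(g(\vartheta))$ of monic polynomials $g=Y^n+g_1Y^{n-1}+\cdots$ over $\kappa$. That $L$-function is a polynomial of degree at most $2$. The Riemann hypothesis for curves bounds the sum by $2q^{1/2}$, as in [We].

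Finally, Bessel's inequality gives $\sum_\nu|P(\varphi',\nu)|^2\leq\sup|\varphi^0|^2$. The sum to be estimated is thus $\ll4^{\sharp\fq}Q^{-1}$. $\square$

\subsection{Proof of the theorem}

The number $V^{-1}I(s)$ is the mean of $\varphi\chi$ over the fibre of $T(F)\backslash T(\A)\to{\cal C}$ containing $s$. Fourier inversion on ${\cal C}$ gives
$$I(s)=V\sum_\nu P(\varphi,\nu)\nu(s)^{-1}.$$
Let $R$ be the number of $\nu$ with $P(\varphi,\nu)\neq0$. By proposition 4.4, lemma 5.1 and the Cauchy--Schwarz inequality,
$$Q^{-o(1)}\leq VR^{1/2}Q^{-1/2+o(1)}.$$
Hence $R\geq Q^{1-o(1)}=\N\fc^{1/2-o(1)}$. By 1.4(1), $L(1/2,\pi_E\otimes\chi\nu)\neq0$ for each of these $R$ characters.

The group ${\cal C}$ is generated by $\sharp\fc+O(1)$ elements. The number of its characters of order at most $m$ is therefore at most $m^{\sharp\fc+O(1)}=Q^{o(1)}$. After discarding them, at least $\N\fc^{1/2-\varepsilon}$ characters remain when $x$ is large. As $\N\fc\to\infty$ with $x$, this proves the theorem. $\square$

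\subsection{Proof of the corollary}

Let $\Sigma$ be the finite set of finite places $v$, not split in $E$, at which $\pi_v$ is square integrable. For $v\in\Sigma$, the group $T(F_v)$ is profinite, so $\pi_v$ contains some character $\chi_v^{-1}$ of it, necessarily of finite order. The map $t\mapsto t/\bar t$ identifies $T(F_v)$ with a compact subgroup of $E_v^\times$. We can thus write $\chi_v(t)=\mu_v(t/\bar t)$, with $\mu_v$ a character of finite order of $E_v^\times$.

By the Grunwald--Wang theorem ([AT], chapter X), there is a Hecke character $\mu$ of $E$, of finite order, with these local components. Put $\chi(t)=\mu(t/\bar t)$. This is a ring class character. By 1.4(2), it satisfies (H): at the places of $\Sigma$ by construction, and at every other place because that place is split or $\pi_v$ is not square integrable. The theorem gives characters $\nu$ of arbitrarily large order with $L(1/2,\pi_E\otimes\chi\nu)\neq0$. The ring class characters $\chi\nu$ also have arbitrarily large order. $\square$

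\bigskip

{\bf Bibliography}

\bigskip

[APR] L. Adleman, C. Pomerance, R. Rumely: {\it On distinguishing prime numbers from composite numbers}, Annals of Math. 117 (1983), p.173-206

[AT] E. Artin, J. Tate: {\it Class field theory}, Benjamin (1968)

[BB] V. Blomer, F. Brumley: {\it On the Ramanujan conjecture over number fields}, Annals of Math. 174 (2011), p.581-605

[BKS] J. Bourgain, S. Konyagin, I. Shparlinski: {\it Product sets of rationals, multiplicative translates of subgroups in residue rings, and fixed points of the discrete logarithm}, Int. Math. Res. Not. (2008)

[COU] L. Clozel, H. Oh, E. Ullmo: {\it Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001), p.327-351

[CN] P. Constantinescu, A. C. Nordentoft: {\it Non-vanishing of geodesic periods of automorphic forms}, arXiv:2404.12982

[CV] C. Cornut, V. Vatsal: {\it Nontriviality of Rankin-Selberg $L$-functions and CM points}, in $L$-functions and Galois representations, London Math. Soc. Lecture Notes 320 (2007), p.121-186

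[DR] H. Darmon, V. Rotger: {\it Diagonal cycles and Euler systems II: the Birch and Swinnerton-Dyer conjecture for Hasse-Weil-Artin $L$-functions}, J. Amer. Math. Soc. 30 (2017), p.601-672

[G] L. J. Goldstein: {\it A generalization of the Siegel-Walfisz theorem}, Trans. Amer. Math. Soc. 149 (1970), p.417-429

[La] S. Lang: {\it Algebraic number theory}, second edition, Springer (1994)

[Li] X. Li: {\it Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024), p.697-733

[MV1] P. Michel, A. Venkatesh: {\it Heegner points and non-vanishing of Rankin/Selberg $L$-functions}, Clay Math. Proc. 7 (2007), p.169-183

[MV2] P. Michel, A. Venkatesh: {\it The subconvexity problem for $GL_2$}, Publ. Math. IHES 111 (2010), p.171-271

[N] A. C. Nordentoft: {\it Equidistribution of $q$-orbits of closed geodesics}, arXiv:2305.18625

[P] K. Prachar: {\it \"Uber die Anzahl der Teiler einer nat\"urlichen Zahl, welche die Form $p-1$ haben}, Monatsh. Math. 59 (1955), p.91-97

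[R] D. Rohrlich: {\it Nonvanishing of $L$-functions for $GL(2)$}, Invent. Math. 97 (1989), p.381-403

[Sa] H. Saito: {\it On Tunnell's formula for characters of $GL(2)$}, Compositio Math. 85 (1993), p.99-108

[Te] N. Templier: {\it Large values of modular forms}, Cambridge J. Math. 2 (2014), p.91-116

[Tu] J. Tunnell: {\it Local $\epsilon$-factors and characters of $GL(2)$}, Amer. J. Math. 105 (1983), p.1277-1307

[VO] J. Van Order: {\it Nonvanishing of self-dual $L$-values via spectral decomposition of shifted convolution sums}, arXiv:1903.06686

[V] A. Venkatesh: {\it Sparse equidistribution problems, period bounds and subconvexity}, Annals of Math. 172 (2010), p.989-1094

[W] J.-L. Waldspurger: {\it Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985), p.173-242

[We] A. Weil: {\it On some exponential sums}, Proc. Nat. Acad. Sci. USA 34 (1948), p.204-207

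[YZZ] X. Yuan, S.-W. Zhang, W. Zhang: {\it The Gross-Zagier formula on Shimura curves}, Annals of Math. Studies 184 (2013)

\end{document}
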